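\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ff}{\mathsf f}
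\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\var}{\varepsilon}

\title[Unconditional relaxation for the Landau--Fermi--Dirac equation]{Unconditional Relaxation to Equilibrium for the Inhomogeneous Landau--Fermi--Dirac Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially inhomogeneous Landau equation with Coulomb interaction and Pauli blocking on the three-dimensional torus. We prove that every global smooth and rapidly decaying solution, however large, is bounded in the Schwartz class uniformly in time, and converges to equilibrium faster than any power of time. No bound on the hydrodynamic fields is assumed. The proof combines a De Giorgi iteration for degenerate and unbounded coefficients, compensated integrability, and a Nash-type inequality at large velocities.
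\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem studied}

We are interested in the long-time behaviour of large solutions $f=f(t,x,v)\in[0,1]$ of the Landau--Fermi--Dirac equation with Coulomb interaction,
\begin{equation}\label{e:main}
\cT f:=\partial_tf+v\cdot\nabla_xf=\nabla\cdot J,\qquad
J:=\int_{\R^3}a(v-v_*)\big(F_*\nabla f-F(\nabla f)_*\big)\dd v_*,
\end{equation}
for $t>0$, $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$. Here $\nabla=\nabla_v$, a star denotes evaluation at $v_*$, and
\[
F:=f(1-f),\qquad a(z):=\frac1{8\pi|z|}\Big(\mathrm{Id}-\frac{z\otimes z}{|z|^2}\Big),\qquad \beta(z):=\nabla\cdot a(z)=-\frac z{4\pi|z|^3}.
\]
With convolutions taken in $v$, we have
\[
J=A\nabla f-Fb,\qquad A:=a*F,\qquad b:=\beta*f,\qquad \nabla\cdot b=-f.
\]
This is Landau's model of Coulomb collisions for fermions. It conserves mass, momentum and energy, and increases the entropy
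\[
S(f):=-\iint\big[f\ln f+(1-f)\ln(1-f)\big]\dd x\dd v.
\]
We set $h(s):=\ln\frac s{1-s}$. An \emph{equilibrium} is a function $\cM(v)$ with $h(\cM)=c_0+c_1\cdot v-c_2|v|^2$ and $c_2>0$.

Desvillettes and Villani~\cite{DV} proved that large solutions of Boltzmann-type equations relax faster than any power of time, \emph{provided} that they satisfy smoothness, decay and positivity bounds uniformly in time. A main motivation of the kinetic De Giorgi theory~\cite{GIMV,GM} is to supply such bounds, see~\cite{Mou}. For moderately soft potentials, that theory reduces regularity to pointwise bounds on the mass, energy and entropy densities~\cite{CSS,HS}, and these have remained assumptions. We show that for~\eqref{e:main} no assumption of this kind is needed.

\begin{definition}[Regular solution]\label{d:reg}
A \emph{regular solution} is a smooth solution $f\not\equiv0$ of~\eqref{e:main} on $(0,\infty)\times\T^3\times\R^3$, with $0\le f\le1$, such that $\jv^N\partial^\gamma_{t,x,v}f$ is bounded for $t$ in each compact subset of $(0,\infty)$, for all $N$ and $\gamma$. Here $\jv:=(1+|v|^2)^{1/2}$.
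\end{definition}

\begin{remark}
Nothing is assumed as $t\to\infty$. Global weak solutions were obtained by Sampaio~\cite{Sam}. Golding and Henderson~\cite{GH} recently constructed global smooth solutions for large data and showed that polynomial decay in $v$ is propagated. We take the solution as given, and our proofs do not use these results.
\end{remark}

The constants in $\lesssim$, $\gtrsim$ and $\sim$ may depend on the solution and on fixed exponents, but never on time or on the velocity scale $R$ used below. Balls of $\R^3$ are denoted by $B_r(v_0)$, and $B_r:=B_r(0)$.

\subsection{Main contributions}

\begin{theorem}[Uniform regularity]\label{t:unif}
Every regular solution satisfies, for all $N$ and $\gamma$,
\[
\sup_{t\ge1}\big\|\jv^N\partial^\gamma_{t,x,v}f(t)\big\|_{L^\infty(\T^3\times\R^3)}<\infty .
\]
\end{theorem}

\begin{theorem}[Relaxation]\label{t:relax}
Let $f$ be a regular solution. There is an equilibrium $\cM$ with the same mass, momentum and energy as $f$, and for all $N$ and $\gamma$,
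\[
\big\|\jv^N\partial^\gamma_{x,v}(f(t)-\cM)\big\|_{L^\infty(\T^3\times\R^3)}\lesssim t^{-N},\qquad t\ge1 .
\]
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item The closest works are~\cite{GH} and the barrier estimate of Golding, Henderson and Silvestre~\cite{GHS}. They show that a bound on $f$ prevents the velocity tails from fattening in finite time. The bound of~\cite{GHS} grows exponentially in time, and estimates of this kind leave open that part of the energy escapes to infinite velocities as $t\to\infty$. Excluding this is the main difficulty here.
\item Relaxation for Landau equations is known near equilibrium~\cite{Guo,CM} and in the spatially homogeneous case; see~\cite{CDH}, and~\cite{ABDL,GGZ} for fermions. To our knowledge, neither uniform regularity nor convergence to the equilibrium with the correct energy was known for arbitrary large solutions of an inhomogeneous Landau equation.
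\item The constants are not explicit, because Proposition~\ref{p:weak} is proved by compactness. All the other steps are quantitative. The bound $f\le1$ is used throughout, and we make no claim about the classical Landau equation.
\end{enumerate}
\end{remarks}

\subsection{Structure of the method}

The energy allows a mass $R^{-2}$ of particles at speed $R\gg1$. The slow particles decelerate them at the rate $R^{-3}$, and only where the slow particles are present. Collisions among the fast particles can accelerate them, and the bound $f\le1$ limits this rate only by $O(1)$. Dispersion improves it to $R^{-5/3}$, which is still too large. We show that the remainder is controlled by the entropy dissipation which the slow particles induce on the fast ones. The steps are:
\begin{align*}
\text{Entropy}
&\xrightarrow{(1)}\text{$L^1$ convergence, with a possible loss of energy}
\xrightarrow{(2)}\text{Ellipticity outside a very small set}\\
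&\xrightarrow{(3)}\text{Control of collisions among fast particles}
\xrightarrow{(4)}\text{Uniform moments}\\
&\xrightarrow{(5)}\text{Theorem~\ref{t:unif}}
\xrightarrow{(6)}\text{Theorem~\ref{t:relax}.}
\end{align*}
Step~(1) (Proposition~\ref{p:weak}) adapts compactness arguments of~\cite{D90,Lions,Sam}. Step~(2) (Proposition~\ref{p:void}) is a De Giorgi iteration in which the ellipticity comes from the level sets being estimated. Its gain of integrability comes from Serre's compensated integrability~\cite{Ser}, which was combined with De Giorgi's method for conservation laws in~\cite{SS}. Steps~(3) and~(4) (Section~\ref{s:tails}) are the main novelty. They use a truncated entropy, as~\cite{GGIV} does in the homogeneous case. Step~(5) follows~\cite{CSS,HS} once pointwise bounds are known. Step~(6) is a short argument in the spirit of~\cite{DV}.

\section{Integral estimates}

\subsection{The coefficients and the entropy dissipation}

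Let $\fa[g]:=|\cdot|^{-1}*g$. For $0\le g\le1$ and $k,\ell>0$, splitting the integrals gives
\begin{equation}\label{e:pauli}
\fa[g]\lesssim\Big(\int g\Big)^{2/3},\qquad
\Big(\int g\Big)^{1+k/3}\lesssim\int g|v|^k,\qquad
|\beta|*g\lesssim\ell\|g\|_\infty+\ell^{-1}\fa[g].
\end{equation}
In particular $\rho:=\int f\dd v$ is bounded in $L^\infty_tL^{5/3}_x$. For $R\gtrsim1$ and a fixed $C$ we also have
\begin{equation}\label{e:shell}
\int_{R\le\jv\le CR}f\,\fa[f]\dd v\lesssim R^2\int_{\jv\ge R}f\dd v .
\end{equation}
To see this, use $\fa[\one_{B_{CR}}]\lesssim R^2$, integrating first in $v_*$ when $\langle v_*\rangle<R$ and first in $v$ otherwise.

We write $|X|_a^2:=a(v-v_*)X\cdot X=|X\times(v-v_*)|^2/(8\pi|v-v_*|^3)$, and define the symmetric matrix $A_0(v)$ by
\[
A_0(v)X\cdot X:=\jv^{-3}\big(|X|^2+|v\times X|^2\big).
\]

\begin{lemma}\label{l:geom}
\textup{(i)} If $O\subset B_1$ and $|O|\ge|B_1|/2$, then $a*\one_O\gtrsim A_0$. If $0\le g\lesssim\jv^{-6}$, then $a*g\lesssim A_0$.

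\textup{(ii)} If $O$ is bounded with $|O|>0$ and $\xi\in L^2(O;\R^3)$, then
\[
\inf_{p\in\R^3,\,\lambda\in\R}\|\xi-p-\lambda v\|_{L^2(O)}\le C_O\|(\xi-\xi_*)\times(v-v_*)\|_{L^2(O\times O)} .
\]
\end{lemma}

\begin{proof}
(i) If $\bar v$ is the barycentre of $O$, then
\[
\int_O|X\times(v-v_*)|^2\dd v_*\gtrsim|X\times(v-\bar v)|^2+|X|^2\gtrsim|X\times v|^2+|X|^2 ,
\]
which gives the lower bound. For the upper bound, use $|X\times(v-v_*)|\le|X\times v|+|X||v_*|$ when $|v-v_*|\ge\jv/2$, and $g_*\lesssim\jv^{-6}$ otherwise.

(ii) We test against moments, as in~\cite{D15}. Take bounded functions $\phi_i$ on $O$ with $\int\phi_i=0$ and $\int\phi_iv=e_i$. Integrating $(\xi-\xi_*)\times(v-v_*)$ against $\phi_i(v_*)$ gives $-\xi(v)\times e_i$ plus an affine function of $v$. So the right-hand side controls the distance from $\xi$ to the affine maps. On this finite-dimensional space, it vanishes only on the maps $p+\lambda v$.
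\end{proof}

Let $\xi:=\nabla f/F$ where $F>0$ and $\xi:=0$ elsewhere, so that $F\xi=\nabla f$. Then $\frac{\mathrm d}{\mathrm dt}S(f)=\int D\dd x$, with
\begin{equation}\label{e:D}
D(t,x):=\frac12\iint FF_*|\xi-\xi_*|_a^2\dd v\dd v_*=\int J\cdot\xi\dd v=\int FA\xi\cdot\xi\dd v-\int f^2\dd v .
\end{equation}
On compact time intervals, Taylor's formula and $0\le f\le1$ give $|\nabla f|^2+|J|^2\le C_NF\jv^{-N}$. All computations involving $h(f)$ are therefore justified by using $\ln\frac{f+\var}{1-f+\var}$ and dominated convergence. The Cauchy--Schwarz inequality gives $\int|J\cdot X|\dd v\le(2D\int FAX\cdot X\dd v)^{1/2}$ for every vector field $X$. Hence
\begin{equation}\label{e:J}
\int|J|\dd v\lesssim D^{1/2}\rho^{5/6},\qquad\int|J\cdot\nabla f|\dd v\lesssim D^{1/2}(D+\rho)^{1/2}.
\end{equation}

\subsection{The energy estimate and the gain of integrability}

Let $\psi=\psi(v)$ be smooth, $\varphi:=f-\psi$, and $\theta\in C^2(\R)$ with $\theta(0)=0$. Set $\Theta:=(1-2\psi)\theta(\varphi)-2\int_0^\varphi r\theta'(r)\dd r$. The chain rule and $\nabla\cdot b=-f$ give
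\begin{multline}\label{e:renorm}
\cT\theta+\theta''A\nabla\varphi\cdot\nabla\varphi=\nabla\cdot(A\nabla\theta-\Theta b)+f(F\theta'-\Theta)\\
+\theta'\,\nabla\cdot(A\nabla\psi)-\big(2\theta+(1-2f)\theta'\big)b\cdot\nabla\psi ,
\end{multline}
where $\theta,\theta',\theta''$ are evaluated at $\varphi$. We use Serre's inequality~\cite{Ser}: if $\mathsf T$ is a compactly supported $C^1$ field of symmetric non-negative $4\times4$ matrices on $\R^4$, with row-wise divergence $\operatorname{Div}\mathsf T$, then
\begin{equation}\label{e:serre}
\int(\det\mathsf T)^{1/3}\lesssim\|\operatorname{Div}\mathsf T\|_{L^1}^{4/3}.
\end{equation}

\begin{lemma}[Local estimates]\label{l:local}
Let $K,\ell\ge1$. Assume that $\psi=0$, or that $\psi$ is an equilibrium and $\ell=1$. Let $\zeta(t,v)\in[0,1]$ be smooth and compactly supported in $(0,\infty)\times B_{K\ell}(v_0)$, with $\ell^{-1}|\partial_t\zeta|+\ell|\nabla\zeta|+\ell^2|\nabla^2\zeta|\le K$. Let $\theta,\tilde\theta\in C^2$ vanish at $0$, with $|\theta''|\le\tilde\theta''$ and $0\le\theta(\varphi)\le s$. Set
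\[
Y:=(f+\|\psi\|_{C^2})\sup_{|r|\le|\varphi|}\big(|\theta'(r)|+|\tilde\theta'(r)|\big),\qquad
\cE:=\iiint_{\operatorname{supp}\zeta}Y\big(\ell+\ell^{-2}\fa[f]\big).
\]
Then, for an absolute constant $C$,
\[
\iiint\zeta\,\tilde\theta''(\varphi)A\nabla\varphi\cdot\nabla\varphi\lesssim K^C\cE,\qquad
\iint\Big(\int\zeta\,\theta(\varphi)\dd v\Big)^2\dd t\dd x\lesssim K^Cs^{2/3}\ell\,\cE^{4/3}.
\]
\end{lemma}

\begin{proof}
Let $\varpi$ be $1$ or a coordinate of $(v-v_0)/\ell$, and let $g:=\zeta\theta(\varphi)$. Multiply~\eqref{e:renorm} by $\varpi\zeta$ and integrate in $v$, moving the derivatives in the divergence term onto $\varpi\zeta$ and $A$. Since $|\theta|+|\Theta|\lesssim Y$, the last bound in~\eqref{e:pauli} gives
\[
\Big|\int\varpi\,\cT g\dd v+\int\varpi\zeta\theta''A\nabla\varphi\cdot\nabla\varphi\dd v\Big|\lesssim K^C\int_{\operatorname{supp}\zeta}Y(\ell+\ell^{-2}\fa[f])\dd v .
\]
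The same holds for $\tilde\theta$. Taking $\varpi=1$ and integrating in $(t,x)$ proves the first estimate. It follows that
\[
\ell\|g\|_{L^1}+\Big\|\int\varpi\,\cT g\dd v\Big\|_{L^1_{t,x}}\lesssim K^C\cE .
\]
Define $\tilde g(t,x,v):=s^{-1}g(t/\ell,\,x+tv_0/\ell,\,v_0+\ell v)\in[0,1]$ and
\[
\mathsf T:=\chi(x)\int\tilde g\,(1,v)\otimes(1,v)\dd v,
\]
where $0\le\chi\in C_c^\infty(\R^3)$ equals $1$ on a period cell. Then $\|\operatorname{Div}\mathsf T\|_{L^1}\lesssim K^Cs^{-1}\ell^{-3}\cE$. On that cell $\det\mathsf T=n^4\det\mathsf V$, where $n=\int\tilde g\dd v$ and $\mathsf V$ is the covariance matrix of $\tilde g/n$. By Chebyshev's inequality, half of the mass of $\tilde g$ lies in an ellipsoid of volume $C(\det\mathsf V)^{1/2}$. Since $\tilde g\le1$, this gives $\det\mathsf T\gtrsim n^6$. We conclude with~\eqref{e:serre} and $\iint n^2=s^{-2}\ell^{-5}\iint(\int g\dd v)^2$.
\end{proof}

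\section{Convergence in $L^1$ and a De Giorgi lemma}

\subsection{Convergence with a possible loss of energy}

For an equilibrium $\cM$ we use the relative entropy
\[
H(g|\cM):=S(\cM)-S(g)-\iint h(\cM)(g-\cM)\ge2\|g-\cM\|_{L^2}^2 .
\]

\begin{proposition}\label{p:weak}
There is an equilibrium $\cM$ such that $\int_T^{T+1}\|f(t)-\cM\|_{L^1}\dd t\to0$ as $T\to\infty$.
\end{proposition}

\begin{proof}
The entropy is bounded in terms of the mass and energy. It is positive because $f$ is continuous, non-zero and decaying. So it increases to some $S_\infty\in(0,\infty)$, and $\int_1^\infty\!\int D<\infty$.

Let $t_n\to\infty$ and $f_n:=f(t_n+\cdot)$ on $t>0$. Along a subsequence, $f_n\rightharpoonup g$ and $F_n\rightharpoonup G$ weakly-$*$. We have
\[
\cT f_n=\nabla\cdot J_n,\qquad\cT F_n=\nabla\cdot\big((1-2f_n)J_n\big)+2J_n\cdot\nabla f_n .
\]
By~\eqref{e:J}, $J_n$ and $J_n\cdot\nabla f_n$ tend to $0$ in $L^1_{\rm loc}$, so $\cT g=\cT G=0$. We apply the averaging lemma~\cite[Theorem~1.1.8]{BGP}: if $g_n$ is bounded in $L^\infty$ and $\cT g_n=\nabla\cdot X_n+Y_n$ with $X_n,Y_n$ bounded in $L^1_{\rm loc}$, then $\int g_n\phi\dd v$ is relatively compact in $L^1_{\rm loc}$ for $\phi\in C_c^\infty$. Using also the energy bound, we extract a subsequence such that, for a.e.\ $(t,x)$,
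\[
f_n(t,x,\cdot)\rightharpoonup g(t,x,\cdot),\quad F_n(t,x,\cdot)\rightharpoonup G(t,x,\cdot),\quad D_n(t,x)\to0,\quad\sup_n\int f_n\jv\dd v<\infty .
\]

Fix such a point with $G(t,x,\cdot)\ne0$. Then $A_n$ converges locally uniformly to the positive definite matrix $a*G$. By~\eqref{e:D}, $f_n$ is bounded in $H^1_{\rm loc}(\R^3)$. Hence $f_n\to g$ in $L^1_v$ and $G=g(1-g)$. Since $D_n\to0$,
\[
(v-v_*)\times\big(G_*\nabla g-G(\nabla g)_*\big)=0 .
\]
Lemma~\ref{l:geom}(ii) on the sets $\{G>\var\}\cap B_{1/\var}$ gives $\nabla g=g(1-g)(p+\lambda v)$ a.e.\ on $\{G>0\}$. Both sides vanish a.e.\ on $\{G=0\}$. Thus $g(t,x,\cdot)$ is locally Lipschitz, and integrating along lines shows that it is an equilibrium.

Consequently $\one_{G>0}$ does not depend on $v$. It also solves the free transport equation, so it is constant. It is not zero, since otherwise $F_n\to0$ in $L^1_{\rm loc}$ and the energy bound would give $S_\infty=0$. So $g(t,x,\cdot)$ is an equilibrium for a.e.\ $(t,x)$, and $f_n\to g$ in $L^1$ on bounded time intervals.

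The superlevel sets of an equilibrium are balls, so the coarea formula gives $\int|\nabla g|\dd v\lesssim(\int g\dd v)^{2/3}$. Hence $\|\nabla g(t)\|_{L^1_{x,v}}\lesssim1$ for a.e.\ $t>0$. Writing $g(t,x,v)=g_0(x-tv,v)$, we get
\[
\|g_0(\cdot-y,\cdot+y/t)-g_0\|_{L^1}\lesssim|y|/t .
\]
Letting $t\to\infty$ shows that $g$ is independent of $(t,x)$. It is thus an equilibrium with the mass and momentum of $f$ and with entropy $S_\infty$. For two such equilibria, $H(\cM_1|\cM_2)$ is a positive multiple of $\int(\cM_1-\cM_2)|v|^2$, and conversely. Both relative entropies therefore vanish, and the limit is unique.
\end{proof}

From now on $\cM$ is this equilibrium. Let $\eta_0:=\frac12\inf_{B_1}\min(\cM,1-\cM)$, and define the exceptional set
\[
\cV:=\Big\{(t,x):\ \big|\{v\in B_1:|f-\cM|>\eta_0\}\big|>\tfrac12|B_1|\Big\},\qquad\cV_j:=\cV\cap\{j\le t\le j+1\}.
\]
For $(t,x)\notin\cV$ we have $\eta_0\le f\le1-\eta_0$ on half of $B_1$, so $A\gtrsim A_0$ by Lemma~\ref{l:geom}.

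\subsection{The De Giorgi iteration}

At this stage we have no pointwise bound on $A$, from above or below, that is uniform in time.

\begin{lemma}[Iteration step]\label{l:DG}
Fix $j\ge2$, $v_0\in\R^3$, $L\ge1$ and $\eta\in(0,\eta_0]$. Let $\omega(t,x)\ge0$ satisfy $\fa[f]\le\Gamma(1+\omega)$ on $B_{L+1}(v_0)$. Assume that $v_0=0$, or that $\cV$ does not meet $\{j-1\le t\le j+2\}$. For $i\ge0$ let $I_i:=[j-2^{-i},j+1+2^{-i}]$, $O_i:=B_{L+2^{-i}}(v_0)$, $l_i:=\eta(1-2^{-i-1})$ and
\[
W_i(t,x):=\one_{I_i}(t)\,\big|\{v\in O_i:|f-\cM|>l_i\}\big|,\qquad\cE_i:=\iint W_i(1+\omega)\dd t\dd x .
\]
Then, with $M:=C_{L,\Gamma}(\langle v_0\rangle/\eta)^C\ge2$,
\begin{equation}\label{e:DG}
\iint W_{i+2}^{\,r}\le M^{i+1}\cE_i^{(14+3r)/15}\qquad\text{for }\tfrac13\le r\le2 .
\end{equation}
\end{lemma}

\begin{proof}
By H\"older's inequality it suffices to treat $r=2$ and $r=1/3$. Apply Lemma~\ref{l:local} with $\psi=\cM$ and a cutoff $\zeta$ equal to $1$ on $I_{i+1}\times O_{i+1}$ and supported in $I_i\times O_i$. Take $\theta=\tilde\theta$ even and zero on $[-l_i,l_i]$, with $0\le\theta''\le1$ and $\theta''=1$ beyond $(l_i+l_{i+1})/2$. Then $\cE\lesssim\cE_i$, and $\theta(\varphi)\gtrsim(2^{-i}\eta)^2$ where $|\varphi|>l_{i+1}$. The second estimate of that lemma gives the case $r=2$.

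Let $t\in I_{i+2}$. If $(t,x)\notin\cV$, Sobolev's inequality for a cutoff of $(|\varphi|-l_{i+1})_+$ gives
\[
(2^{-i}\eta)^2W_{i+2}^{1/3}\lesssim\langle v_0\rangle^3\int\zeta\theta''(\varphi)A\nabla\varphi\cdot\nabla\varphi\dd v+4^iW_i .
\]
If $(t,x)\in\cV$, then $v_0=0$ and $W_i\ge|B_1|/2$, so $W_{i+2}^{1/3}\lesssim W_i$. Integrating and using the first estimate of Lemma~\ref{l:local} gives the case $r=1/3$.
\end{proof}

Fix $m\ge10$, and choose $\Lambda$ such that $\sigma(v):=\Lambda\jv^{-m}\ge2\cM(v)$. We follow the part of $f$ above this barrier:
\[
u:=(f-\sigma)_+,\qquad\ff:=f\one_{f>\sigma},\qquad
\alpha_j:=\Big\|\int\ff\jv^{-1}\dd v\Big\|_{L^2([j-1,j+2]\times\T^3)} .
\]
Note that
\begin{equation}\label{e:split}
u\le\ff\le2|f-\cM|,\qquad\fa[f]\le\fa[\ff]+C\jv^{-1}.
\end{equation}
By~\eqref{e:pauli}, $\alpha_j^2\lesssim\int_{j-1}^{j+2}\!\int(\int\ff\dd v)^{4/3}$. Interpolating between Proposition~\ref{p:weak} and the $L^{5/3}$ bound on $\rho$, we find that $\alpha_j\to0$.

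\begin{proposition}[Superlinear bounds at bounded velocities]\label{p:void}
For each $L\ge1$ and all large enough $j$,
\[
|\cV_j|\le\alpha_j^{3.9},\qquad\int_j^{j+1}\!\!\iint_{|v|\le L}\ff\le\alpha_j^{2.9}.
\]
\end{proposition}

\begin{proof}
Use Lemma~\ref{l:DG} with $v_0=0$, $\eta=\min(\eta_0,\inf_{B_L}\cM)$ and $\omega=\int\ff\jv^{-1}\dd v$. This $\omega$ is admissible by~\eqref{e:split} and $f\le1$. Set $y_i:=\cE_{2i}$ and $N:=M^2$. The cases $r=1,2$ of~\eqref{e:DG} give, for every $i$,
\[
y_{i+1}\le N^{i+1}\big(y_i^{17/15}+\alpha_jy_i^{2/3}\big),\qquad|\cV_j|\lesssim N^{i+1}y_i^{4/3},\qquad\int_j^{j+1}\!\!\iint_{|v|\le L}\ff\le y_i .
\]
Moreover $y_0\to0$ as $j\to\infty$. As long as $\alpha_j^{2.97}<y_i\le1$, we have $y_{i+1}\le2N^{i+1}y_i^{1+1/300}$. For large $j$, induction gives $y_i\le y_0N^{-300i}$ up to the first index $i$ with $y_i\le\alpha_j^{2.97}$. At that index $N^i\le N\alpha_j^{-0.01}$, and both bounds follow. If there is no such index, then $y_i\le N^{-300i}$ for all $i$ and both left-hand sides vanish.
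\end{proof}

\section{Large velocities and uniform moments}\label{s:tails}

In this section $R,R'\in\{1,2,4,\dots\}$, and $\sum_{R'\sim R}$ runs over those $R'$ for which $R'/R$ lies between two absolute constants. Let
\[
\Sigma_R:=\{R\le\jv<2R\},\quad\Sigma_R^*:=\{R/2\le\jv<4R\},\quad\ff_R:=\ff\one_{\Sigma_R},\quad\rho_R:=\int\ff_R\dd v .
\]
Tile $\R^3$ by cubes $Q_n$, $n\in\mathbb Z^3$, of side $\ell:=R^{3/10}$, and define a coarse-grained $L^{3/2}$ norm by
\[
[g]_R:=\ell^{-1}\Big(\sum_n\Big(\int_{Q_n}|g|\dd v\Big)^{3/2}\Big)^{2/3}.
\]
These norms are equivalent for comparable values of $R$. If $g$ is supported in $B_{CR}$, H\"older's inequality gives
\begin{equation}\label{e:coarse}
R^{-1}\|g\|_{L^1}\lesssim[g]_R\le\|g\|_{L^{3/2}}\lesssim R^{1/2}\|g\|_{L^2}.
\end{equation}
We use five functions of time. They measure the friction, the interaction, two kinds of concentration, and the mass in the exceptional set:
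\begin{gather*}
\cF_R:=R^{-3}\int\rho_R\dd x,\qquad\cI_R:=R^{-2}\iint\ff_R\,\fa[\ff],\\
\cP_R:=R^{-1}\int[\ff_R]_R^2\dd x,\qquad\cY_R:=R^{-5/3}\iint\ff_R^{5/3},\qquad\cB_R:=R^{-8/5}\int\one_{\cV}\rho_R\dd x .
\end{gather*}
Let $\cA_R$ be their sum, and set
\[
\cA^k:=\sum_RR^k\cA_R,\qquad\cU_R:=\iint_{\Sigma_R}u,\qquad\Phi_k:=\iint u\jv^k .
\]
By~\eqref{e:shell}, \eqref{e:coarse} and $f\le1$,
\begin{equation}\label{e:triv}
\int\rho_R^2\dd x\lesssim R^3\cP_R,\qquad\cP_R+\cY_R\lesssim R^3\cF_R,\qquad\cA_R\lesssim\iint_{\jv\ge R}f\lesssim R^{-2}.
\end{equation}
In particular $\cA^{3/2}$ is bounded, and every $\cA^k$ is bounded on compact time intervals.

\subsection{The friction estimate}

\begin{lemma}\label{l:friction}
For each $k\ge1$ there is $c>0$ such that
\[
\frac{\mathrm d}{\mathrm dt}\Phi_k+c\sum_RR^k\cF_R\lesssim\sum_RR^k\big(\cI_R+\cY_R+\cB_R+R^{-1}\cF_R\big).
\]
\end{lemma}

\begin{proof}
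Let $w:=\jv^k$, $f^\flat:=\min(f,\sigma)$, $F^\flat:=f^\flat(1-f^\flat)$ and $U:=F-F^\flat=u(1-f-\sigma)$. Then $|U|\le u$ and $U\ge u-2\ff^2$. In~\eqref{e:renorm} take $\psi=\sigma$ and convex functions $\theta$ increasing to $r\mapsto r_+$. We obtain
\[
\frac{\mathrm d}{\mathrm dt}\Phi_k\le\iint\big[u\nabla\cdot(A\nabla w)+Ub\cdot\nabla w\big]
+\iint_{f>\sigma}w\big[\nabla\cdot(A\nabla\sigma)-(1-2\sigma)b\cdot\nabla\sigma+\sigma f\big].
\]
The last term is $O(\iint\ff\jv^{k-4})$. In the other terms we split $(A,b)=(a*F^\flat,\beta*f^\flat)+(a*U,\beta*u)$.

For $0\le g\le\sigma$ and $|v|\ge1$, separating $|v_*|\le|v|/2$ from its complement gives
\[
a*g=a(v)\int g+O(|v|^{-2}),\qquad\beta*g=\beta(v)\int g+O(|v|^{-3}).
\]
Also $a(v)\nabla w=a(v)\nabla\sigma=0$. Let $\rho^\flat:=\int f^\flat\dd v\lesssim1$. The first pair then contributes the integrand
\[
-\frac{\rho^\flat}{4\pi}\big(kU+m\sigma\one_{f>\sigma}\big)\jv^{k-3}+O(\ff\jv^{k-4})
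\le\Big(-\frac{\rho^\flat}{4\pi}\ff+C\ff^2\Big)\jv^{k-3}+C\ff\jv^{k-4}.
\]
For $|v|\le1$ the whole integrand is covered by the error term. Since $\rho^\flat\gtrsim1$ outside $\cV$, this gives the friction term, with errors of the stated form.

For the second pair, the most singular terms are symmetrized, using that $\beta$ is odd:
\[
\int\big(u\,\beta*U+U\,\beta*u\big)\cdot\nabla w\dd v=\frac12\iint(uU_*+Uu_*)\,\beta(v-v_*)\cdot\big(\nabla w-(\nabla w)_*\big)\dd v\dd v_* .
\]
We have $|\nabla w-(\nabla w)_*|\lesssim|v-v_*|(\jv^{k-2}+\langle v_*\rangle^{k-2})$. So this term, like $\int u\,(a*U):\nabla^2w$, is $O(\int u\,\fa[u]\jv^{k-2})$. The terms containing derivatives of $\sigma$ are bounded by
\[
C\int_{f>\sigma}w\sigma\big(\jv^{-2}\fa[u]+\jv^{-1}|\beta|*u\big)\dd v\lesssim\int\ff\,\fa[u]\jv^{k-2}\dd v+\int u\,\sigma w\dd v .
\]
Here the region $|v-v_*|\le\jv/2$ in $|\beta|*u$ was integrated first in $v$. Since $u\le\ff$ and $\sigma\lesssim\jv^{-4}$, the proof is complete.
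\end{proof}

\begin{lemma}\label{l:inter}
We have
\begin{equation}\label{e:inter}
\cI_R\lesssim\sum_{R'\sim R}(\cP_{R'}+\cY_{R'})+R^{-2}\sum_{R'}\frac1{\max(R,R')}\int\rho_R\rho_{R'}\dd x .
\end{equation}
Moreover $\sum_RR^{3/2}\cI_R\lesssim\sum_RR^{3/2}(\cP_R+\cY_R)$.
\end{lemma}

\begin{proof}
Non-adjacent shells are at distance $\gtrsim\max(R,R')$, and give the last sum. For $g:=\ff\one_{\Sigma_R^*}$ it remains to show
\[
\iint\frac{gg_*}{|v-v_*|}\lesssim\|g\|_{L^2}^2+R[g]_R^2 .
\]
Let $g_n:=\int_{Q_n}g$. The region $|v-v_*|\le1$ gives $C\|g\|_{L^2}^2$. The region $1\le|v-v_*|\le4\ell$ gives $C\sum g_n^2\le C\ell^2[g]_R^2$. The rest gives $C\ell^{-1}\sum g_ng_{n'}\langle n-n'\rangle^{-1}$. This is $O(R[g]_R^2)$ by Young's inequality, since $(\sum_{|n|\le CR/\ell}\langle n\rangle^{-3/2})^{2/3}\lesssim R/\ell$.

By~\eqref{e:triv}, $R^{3/2}$ times the $(R,R')$ term of the last sum in~\eqref{e:inter} is at most
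\[
C\Big(\frac{\min(R,R')}{\max(R,R')}\Big)^{1/4}\big(R^{3/2}\cP_R\big)^{1/2}\big(R'^{3/2}\cP_{R'}\big)^{1/2}.
\]
Summing proves the second claim.
\end{proof}

\subsection{The entropy dissipation on a shell}

Define the Fisher information
\[
d_R(t,x):=\int_{\Sigma_R^*\cap\{f>R^{-3}\}}\frac{A_0\nabla f\cdot\nabla f}f\dd v .
\]

\begin{lemma}\label{l:entropy}
For large $R$ and $1\le T<T'$,
\[
\int_T^{T'}\!\!\int\one_{\cV^c}\,d_R\dd x\dd t\lesssim(\ln R)^2\sum_{R'\sim R}\Big(\cU_{R'}(T)+\int_T^{T'}(\cF_{R'}+\cI_{R'})\dd t\Big).
\]
\end{lemma}

\begin{proof}
Let $\chi(v)\in[0,1]$ equal $1$ on $\Sigma_R^*$ and be supported in $\Omega:=\{R/4\le\jv\le8R\}$, with $|\nabla\chi|\lesssim R^{-1}$. Let $s_0:=R^{-3}$, so that $s_0>\sigma$ on $\Omega$. Set
\[
\tilde u:=(f-s_0)_+,\quad g:=(h(f)-h(s_0))_+,\quad\Psi:=\int_0^f(h(s)-h(s_0))_+\dd s,\quad F^+:=F\one_{f>s_0}.
\]
On $\Omega$ we have $0\le\Psi\lesssim u\ln R$ and $F^+(1+g^2)\lesssim\ff(\ln R)^2$. Also
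\[
-\frac{\mathrm d}{\mathrm dt}\iint\chi^2\Psi=\iint_{f>s_0}J\cdot(\chi^2\xi+2g\chi\nabla\chi).
\]
On $\{f>s_0\}$ write $J=J^++J^-$, where $b^-:=\beta*\min(f,s_0)$ and
\[
J^+:=F^+\int a(v-v_*)F_*^+(\xi-\xi_*)\dd v_*,\qquad J^-:=F^+\big(a*(F-F^+)\big)\xi-F^+b^- .
\]
Fix $(t,x)$ and set
\[
D_\chi:=\frac12\iint F^+F_*^+|\chi\xi-\chi_*\xi_*|_a^2,\qquad
\mathrm{Err}:=(\ln R)^2\int_\Omega\ff\big(R^{-3}+R^{-2}\fa[f]\big)\dd v .
\]
Symmetrization and $F^+\xi=\nabla\tilde u$ give
\[
\int J^+\cdot\chi^2\xi=D_\chi-\frac12\iint(\chi-\chi_*)^2a(v-v_*)\nabla\tilde u\cdot(\nabla\tilde u)_* .
\]
The mixed second derivatives of $(\chi-\chi_*)^2a(v-v_*)$ are $O(R^{-2}|v-v_*|^{-1})$, and vanish unless $v$ or $v_*$ lies in $\Omega$. After two integrations by parts, the last term is therefore $O(\mathrm{Err})$.

In $\int J^+\cdot2g\chi\nabla\chi$ write $\chi(\xi-\xi_*)=(\chi\xi-\chi_*\xi_*)+(\chi_*-\chi)\xi_*$. The first part is at least $-\frac12D_\chi-C\,\mathrm{Err}$ by the Cauchy--Schwarz inequality. The second is $O(\mathrm{Err})$ after one integration by parts in $v_*$.

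The first term of $J^-$ contributes at least $-\int F^+g^2A\nabla\chi\cdot\nabla\chi\ge-C\,\mathrm{Err}$, by completing the square. The second contributes
\[
-\int\chi^2s_0\tilde u+2\int(\tilde u-F^+g)\chi\,b^-\cdot\nabla\chi .
\]
This is $O(\mathrm{Err})$, because $|b^-|\lesssim s_0R+\fa[f]/R$. Altogether,
\[
\frac{\mathrm d}{\mathrm dt}\iint\chi^2\Psi+\frac12\int D_\chi\dd x\lesssim\int\mathrm{Err}\dd x .
\]
Outside $\cV$, restrict $D_\chi$ to $v_*\in B_1$, where $\chi_*=0$. Lemma~\ref{l:geom}(i) then gives $D_\chi\gtrsim d_R$. We conclude by integrating in time and using~\eqref{e:split}.
\end{proof}

\subsection{A Nash-type inequality}

The gain $R^{-1/90}$ in the next lemma is what allows the energy to be large. It comes from the anisotropy of $A_0$: a set on which the diffusion is slow must be wide in the angular directions, and so meets many cubes $Q_n$.

\begin{lemma}\label{l:nash}
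For large $R$ and every $(t,x)$, with $g:=\ff\one_{\Sigma_R^*}$,
\[
R^{-5/3}\int\ff_R^{5/3}\dd v\lesssim R^{-1/90}\ln R\,\Big(d_R+R^{-3}\rho_R+R^{-1}[g]_R^2\Big).
\]
\end{lemma}

\begin{proof}
The region $f\le2R^{-2-1/60}$ contributes at most $CR^{-3-1/90}\rho_R$. There remain $O(\ln R)$ dyadic levels $s\in[R^{-2-1/60},1]$, and for each of them we bound $s^{5/3}|\{f>s\}\cap\Sigma_R|$. Note that $s/2>R^{-3}>\sigma$ on $\Sigma_R^*$. Set
\[
r:=R^{-2/3-1/180}s^{-1/3},\qquad\text{so that}\qquad r\le1\le\ell\le Rr .
\]
Identify $v$ with $(|v|,v/|v|)\in\R\times\mathbb S^2$, with the product metric and its gradient $\nabla'$. On $\Sigma_R^*$ we have $A_0\nabla f\cdot\nabla f\gtrsim R^{-3}|\nabla'f|^2$, and $\mathrm dv$ is comparable to $R^2$ times the Riemannian measure. Cover $\Sigma_R$, with bounded overlap, by balls $\Pi\subset\Sigma_R^*$ of radius $r$ for this metric. Each has Lebesgue measure comparable to $V:=R^2r^3$. Each lies within distance $1$ of a spherical cap of radius $O(Rr)$, so it meets $O((Rr/\ell)^2)$ cubes.

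Suppose first that $|\{f>s/2\}\cap\Pi|\le|\Pi|/2$. Poincar\'e's inequality for $(\sqrt f-\sqrt{s/2})_+$ gives
\[
s\,|\{f>s\}\cap\Pi|\lesssim r^2R^3\int_{\Pi\cap\{f>s/2\}}\frac{A_0\nabla f\cdot\nabla f}f\dd v .
\]
These balls contribute in total at most $Cs^{2/3}r^2R^3d_R=CR^{5/3-1/90}d_R$.

Let $N$ be the number of the other balls. On each of them $\int_\Pi g\gtrsim sV$. H\"older's inequality over the cubes that they meet gives
\[
sNV\lesssim\ell\,[g]_R\big(N(Rr/\ell)^2\big)^{1/3}.
\]
We square this and use $N\le N^{4/3}$, which holds because $N$ is an integer. This yields
\[
s^{5/3}NV\lesssim s^{-1/3}R^{-2/3}r^{-5/3}\ell^{2/3}[g]_R^2=s^{2/9}R^{\frac49+\frac1{108}+\frac15}[g]_R^2\le R^{\frac23-\frac1{90}}[g]_R^2 .\qedhere
\]
\end{proof}

\subsection{Collisions among fast particles}

For $q\in[0,m-6]$ consider the condition
\begin{equation}\label{e:Mq}
\sup_{t\ge1}\iint f\jv^{2+q}<\infty .
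\end{equation}
It holds for $q=0$ by conservation of mass and energy. Let $\kappa:=1/100$.

\begin{proposition}[Concentration estimate]\label{p:key}
Assume~\eqref{e:Mq}. For all $R$, all $T\ge1$ and all $T'\in[T+2,\infty]$,
\begin{equation}\label{e:key}
\int_{T+1}^{T'-1}\big(\cY_R+R^{q/3}\cP_R\big)\dd t\lesssim R^{-\kappa}\sum_{R'\sim R}\Big(\cU_{R'}(T)+\int_T^{T'}\cA_{R'}\dd t\Big).
\end{equation}
Moreover, for all integers $j\ge2$,
\begin{equation}\label{e:bad}
\int_j^{j+1}\cB_R\dd t\lesssim R^{-9/5-q/2}\,|\cV_j|^{13/25}.
\end{equation}
\end{proposition}

\begin{proof}
For bounded $R$, both estimates follow from~\eqref{e:triv} and $\rho_R\lesssim R^3$. Let $R$ be large. Outside $\cV$ we use Lemmas~\ref{l:nash} and~\ref{l:entropy}. On $\cV$ we use $R^{-5/3}\int\ff_R^{5/3}\dd v\le R^{-1/15}R^{-8/5}\rho_R$. This gives
\begin{equation}\label{e:Y}
\int_T^{T'}\cY_R\lesssim R^{-1/90}(\ln R)^3\sum_{R'\sim R}\Big(\cU_{R'}(T)+\int_T^{T'}\cA_{R'}\Big).
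\end{equation}

We turn to $\cP_R$. Let $\theta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Let $\tilde\theta$ vanish on $(-\infty,\frac12]$, with $\tilde\theta''=|\theta''|$. Set $\theta_s:=s\theta(\cdot/s)$ and $\tilde\theta_s:=s\tilde\theta(\cdot/s)$. Summing over dyadic $s\in[R^{1-m},1]$, we have
\[
\ff_R\le\ff_R\one_{f\le2R^{1-m}}+2\sum_s\theta_s(f)\one_{\Sigma_R}.
\]
By~\eqref{e:coarse}, the first term contributes at most $CR^{4-m}\cF_R$ to $\cP_R$, which is acceptable.

Fix $s$ and a time interval $I$ of length $1/\ell$ that meets $[T+1,T'-1]$. The concentric interval $3I$ lies in $[T,T']$. For each cube $Q_n$ meeting $\Sigma_R$, apply Lemma~\ref{l:local} with $\psi=0$, the functions $\theta_s,\tilde\theta_s$, and a cutoff equal to $1$ on $I\times Q_n$ and supported in $3I\times3Q_n$. Here $K\lesssim1$ and $Y\lesssim\ff\one_{f>s/2}$. The corresponding quantities $\cE_n$ satisfy $\sum_n\cE_n\lesssim\ell\mu_s+\ell^{-2}\nu$, where
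\[
\mu_s:=\int_{3I}\iint_{\Sigma_R^*}\ff\one_{f>s/2}\lesssim\ell^{-1}R^{-2-q},\qquad
\nu:=\int_{3I}\iint_{\Sigma_R^*}\ff\,\fa[f]\lesssim\ell^{-1}R^{-q},
\]
by~\eqref{e:Mq} and~\eqref{e:shell}. Minkowski's inequality now gives
\begin{align*}
\int_I\!\int[\theta_s(f)\one_{\Sigma_R}]_R^2\dd x\dd t
&\le\ell^{-2}\Big(\sum_n\Big\|\int_{Q_n}\theta_s(f)\dd v\Big\|_{L^2(I\times\T^3)}^{3/2}\Big)^{4/3}\\
&\lesssim\ell^{-1}s^{2/3}\Big(\sum_n\cE_n\Big)^{4/3}
\lesssim R^{-q/3}s^{2/3}\big(R^{-2/3}\mu_s+\ell^{-4}\nu\big).
\end{align*}
We sum over the $O(\ln R)$ levels by the Cauchy--Schwarz inequality, using $\sum_ss^{2/3}\one_{f>s/2}\lesssim f^{2/3}$. Then we sum over disjoint intervals $I$. Since $R\ell^{-4}=R^{-1/5}$, we obtain with~\eqref{e:split}
\[
R^{q/3}\int_{T+1}^{T'-1}\cP_R\lesssim\ln R\sum_{R'\sim R}\int_T^{T'}\big(\cY_{R'}+R^{-1/5}(\cF_{R'}+\cI_{R'})\big).
\]
Together with~\eqref{e:Y}, this proves~\eqref{e:key}.

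Finally apply Lemma~\ref{l:local} with $R$ in place of $\ell$, with $\psi=0$ and $\theta(r)=\tilde\theta(r)=r$, on time intervals of length $1/R$. Take a cutoff equal to $1$ on $\Sigma_R$ and supported in $\Sigma_R^*$. Then $\cE\lesssim R^{-2-q}$ by~\eqref{e:shell}. Summing over $R$ intervals gives $\|\rho_R\|_{L^2([j,j+1]\times\T^3)}\lesssim R^{-1/3-2q/3}$. Therefore
\[
\iint_{\cV_j}\rho_R\lesssim\big(R^{-1/3-2q/3}|\cV_j|^{1/2}\big)^{24/25}\big(R^3|\cV_j|\big)^{1/25}\le R^{-1/5-q/2}|\cV_j|^{13/25},
\]
which is~\eqref{e:bad}.
\end{proof}

\subsection{Uniform moments}

We first close the estimates with the weight $k=3/2$.

\begin{proposition}\label{p:close}
Let $\cG(T):=\int_T^\infty\cA^{3/2}\dd t$. If~\eqref{e:Mq} holds, then for $T\ge1$,
\begin{equation}\label{e:decay}
\Phi_{3/2}(T)+\cG(T)+\sum_{j\ge T}|\cV_j|^{13/25}\lesssim T^{-(q+1/2)/3}.
\end{equation}
\end{proposition}

\begin{proof}
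Write $\Phi=\Phi_{3/2}$ and $\cA=\cA^{3/2}$. By~\eqref{e:triv},
\begin{equation}\label{e:alpha}
\alpha_j^2\lesssim\Big(\sum_R\Big(R\int_{j-1}^{j+2}\cP_R\Big)^{1/2}\Big)^2\lesssim\int_{j-1}^{j+2}\cA .
\end{equation}
Let $T+6\le T'<\infty$. Lemmas~\ref{l:friction} and~\ref{l:inter} give
\begin{equation}\label{e:close}
\Phi(T')+\int_T^{T'}\cA\lesssim\Phi(T)+\int_T^{T'}\sum_RR^{3/2}\big(\cP_R+\cY_R+R^{-1}\cF_R+\cB_R\big).
\end{equation}
On $[T,T+3]$ and $[T'-3,T']$ we bound the last integrand by $\cA$. On the remaining interval we fix $R_0$ and distinguish three contributions. The sums over $j$ below are restricted to $[j-1,j+2]\subset[T,T']$.
\begin{itemize}
\item The first three terms with $R\ge R_0$ give at most $CR_0^{-\kappa}(\Phi(T)+\int_T^{T'}\cA)$, by~\eqref{e:key} with $q=0$.
\item The first three terms with $R<R_0$ give at most $C_{R_0}\sum_j\alpha_j^{2.9}$ for large $T$, by~\eqref{e:triv} and Proposition~\ref{p:void} with $L=2R_0$.
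\item The terms $\cB_R$ give at most $C\sum_j|\cV_j|^{13/25}\le C\sum_j\alpha_j^{2.02}$, by~\eqref{e:bad} and Proposition~\ref{p:void}.
\end{itemize}
Both exponents of $\alpha_j$ exceed $2$, and $\alpha_j\to0$. We choose $R_0$ large and then $T$ large. By~\eqref{e:alpha}, the three contributions are then at most $C\Phi(T)$ plus an arbitrarily small multiple of $\int_T^{T'}\cA$, which we absorb. Since $\cA$ is bounded, we deduce that $\cG(T)<\infty$. Letting $T'\to\infty$ gives
\begin{equation}\label{e:G}
\cG(T)\lesssim\Phi(T)+\int_T^{T+3}\cA\qquad\text{for large }T .
\end{equation}

Splitting at $\jv=L\ge1$ and using~\eqref{e:Mq}, we have $\Phi\lesssim L^3\cA+L^{-q-1/2}$. We average~\eqref{e:G} over $[T,2T]$, with $L=\var T^{1/3}$. For large $T$ this gives
\[
\cG(2T)\le C\var^3\cG(T)+C_\var T^{-(q+1/2)/3}.
\]
Choosing $\var$ small and iterating proves the bound on $\cG$. The same splitting then bounds the average of $\Phi$ over $[T/2,T]$, and~\eqref{e:close} transfers this bound to $\Phi(T)$. The bound on the sum follows from Proposition~\ref{p:void} and~\eqref{e:alpha}.
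\end{proof}

\begin{proposition}\label{p:moments}
For every $k$, $\sup_{t\ge1}\iint f\jv^k<\infty$.
\end{proposition}

\begin{proof}
Consider the property
\begin{equation}\label{e:Hk}
\sup_{t\ge1}\Phi_k+\int_1^\infty\cA^k<\infty .
\end{equation}
It holds for $k=3/2$. Assume it for some $k\in[3/2,m-4]$, and set $q:=(k-2)_+$. Since $f\le u+\sigma$, condition~\eqref{e:Mq} holds. We claim that, for some $\delta\in(0,1)$ depending only on $m$,
\begin{equation}\label{e:gain}
\int_2^\infty(\cP_R+\cY_R+\cB_R+\cI_R)\lesssim R^{-k-\delta}.
\end{equation}
Lemma~\ref{l:friction} then gives~\eqref{e:Hk} for $k+\delta/2$. After finitely many steps we reach $k=m-4$. As $m$ is arbitrary, this proves the proposition.

For $\cP_R$ and $\cY_R$, the claim follows from~\eqref{e:key}. With~\eqref{e:triv}, that estimate also gives
\begin{equation}\label{e:rho}
\int_2^\infty\!\!\int\rho_R^2\lesssim R^{3-k-q/3-\kappa}.
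\end{equation}
For $\cB_R$, we use~\eqref{e:Mq} up to the time $\lceil R^{3/2}\rceil+1$, and~\eqref{e:bad} and~\eqref{e:decay} afterwards:
\[
\int_2^\infty\cB_R\lesssim R^{\frac32-\frac85-2-q}+R^{-\frac95-\frac q2}R^{-\frac q2-\frac14}\lesssim R^{-2-q-\frac1{20}}\le R^{-k-\frac1{20}}.
\]

For $\cI_R$, it remains to treat the last sum in~\eqref{e:inter}. By~\eqref{e:rho}, the Cauchy--Schwarz inequality and $k>1$, the terms with $R'\ge R$ contribute $O(R^{-k-\kappa/2})$. Let $R'<R$, and set $\var:=\kappa/(2m)$ and $T:=2+(R^{1-\var}/R')^3$. Since $\rho_{R'}\lesssim R'^3$,
\[
R^{-3}\int_2^T\!\!\int\rho_R\rho_{R'}\lesssim R^{-k-3\var}.
\]
For later times let $L:=\max(R',T^{1/3})$. By~\eqref{e:triv}, \eqref{e:key}, \eqref{e:Hk} and~\eqref{e:decay},
\[
\int_T^\infty\!\!\int\rho_{R'}^2\lesssim R'^{\,3-q/3}\min\big(R'^{-k},\,R'^{-3/2}T^{-(q+1/2)/3}\big)\le R'^{\,3-q/3}R'^{\,q-k}L^{-q}.
\]
The last inequality is clear if $q=0$ or $L=R'$. Otherwise $q-k=-2$, and we use the second entry of the minimum. Now
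\[
L\ge R'^{1/3}(R^{1-\var}/R')^{2/3}\qquad\text{and}\qquad3+q-k>0 ,
\]
so that
\[
\int_T^\infty\!\!\int\rho_{R'}^2\lesssim R'^{\,3+q-k}R^{-2q(1-\var)/3}\le R^{3-k+q/3+\var q}.
\]
Combining this with~\eqref{e:rho} and $\var q\le\kappa/2$ gives $R^{-3}\int_T^\infty\!\int\rho_R\rho_{R'}\lesssim R^{-k-\kappa/4}$. There are $O(\ln R)$ values of $R'<R$, so~\eqref{e:gain} follows.
\end{proof}

\section{Uniform regularity and rate of convergence}

\subsection{Proof of Theorem~\ref{t:unif}}

We begin with pointwise bounds. By~\eqref{e:pauli} and Proposition~\ref{p:moments}, $\omega:=\rho^{2/3}$ is bounded in $L^\infty_tL^{14}_x$ and $\fa[f]\lesssim\omega$. Lemma~\ref{l:DG} with $L=1$ and $r=14/13$, followed by H\"older's inequality, gives
\[
\cE_{i+2}\lesssim M^{i+1}\cE_i^{16/15}.
\]
Hence $\cE_i\to0$ if $\cE_0\le M^{-C}$ with $C$ large. Moreover
\[
\cE_0\lesssim(\lambda_j(v_0)/\eta)^{13/14},\qquad\text{where }\lambda_j(v_0):=\|f-\cM\|_{L^1([j-1,j+2]\times\T^3\times B_2(v_0))}.
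\]
Choosing $\eta$ accordingly, we get
\[
|f-\cM|\lesssim\langle v_0\rangle^C\lambda_j(v_0)^{1/C}\qquad\text{on }[j,j+1]\times\T^3\times B_1(v_0).
\]
We use this first with $v_0=0$. By Proposition~\ref{p:weak}, it shows that $\cV$ contains no large times. For large $j$ we may therefore use it with every $v_0$. With Proposition~\ref{p:moments} and Lemma~\ref{l:geom}, we conclude that for some $t_1$,
\begin{equation}\label{e:point}
f\lesssim\jv^{-N}\ \text{ for all }N,\qquad A\sim A_0,\qquad|b|\lesssim1\qquad(t\ge t_1).
\end{equation}

Let $\mathcal Q_r:=(-r^2,0]\times B_{r^3}\times B_r$. We use two interior estimates for smooth solutions on $\mathcal Q_2$, with $\tilde A$ uniformly elliptic and $\tilde B$ bounded.
\begin{enumerate}
\item[(a)] (\cite{GIMV}, \cite[Theorem~7]{GM}) If $\cT g=\nabla\cdot(\tilde A\nabla g)+\tilde B\cdot\nabla g+\tilde S$ and $|\tilde S|\le1$, then $\|g\|_{C^\alpha(\mathcal Q_1)}\lesssim\|g\|_\infty+\|\tilde S\|_\infty$. The exponent $\alpha>0$ and the constant depend only on the bounds on $\tilde A$ and $\tilde B$.
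\item[(b)] (\cite[Theorem~3.9]{IM}, see also~\cite{HS}) Let $\cT g=\tilde A:\nabla^2g+\tilde B\cdot\nabla g+\tilde S$, with $\tilde A,\tilde B$ bounded in $C^\alpha$. Then, on $\mathcal Q_1$, the $C^{\alpha/3}$ norms of $g,\nabla g,\nabla^2g$ and the $C^{2/3}_x$ norm of $g$ are $\lesssim\|g\|_\infty+\|\tilde S\|_{C^\alpha}$.
\end{enumerate}
The H\"older norms here are Euclidean. Following~\cite{CSS}, around $(t_0,x_0,v_0)$ we use the change of variables
\[
(t,x,v)\mapsto\big(t_0+r^2t,\ x_0+r^2tv_0+r^3A_0(v_0)^{1/2}x,\ v_0+rA_0(v_0)^{1/2}v\big),\qquad r=c\langle v_0\rangle^{-C}.
\]
It preserves $\cT$ up to the factor $r^2$. We have $A_0(v)\sim A_0(v_0)$ for $|v-v_0|\le1$, so by~\eqref{e:point} the new diffusion matrix is uniformly elliptic. If $C$ is large, boundedness of the drift and H\"older bounds on the coefficients are inherited uniformly in $v_0$. Undoing the change of variables costs only powers of $\langle v_0\rangle$.

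Say that a family of smooth functions belongs to $\cC$ if it is bounded in $C^\alpha(\{t\ge t_*\})$ for some $\alpha>0$ and $t_*$. Say that it belongs to $\cC_\infty$ if in addition it is uniformly $O(\jv^{-N})$ for every $N$. Then $\cC\cdot\cC_\infty\subset\cC_\infty$. By interpolation, convolution with $a$ or $\beta$ maps $\cC_\infty$ to $\cC$. Equation~\eqref{e:main} reads
\[
\cL f:=\cT f-\nabla\cdot(A\nabla f)+\mathsf b\cdot\nabla f=fF,\qquad\mathsf b:=(1-2f)b .
\]
Estimate (a) gives $f\in\cC_\infty$. Hence $A$, $\nabla\cdot A$ and $\mathsf b$ belong to $\cC$. For $0<|y|\le1$ let $\delta_yg:=|y|^{-3/5}(g(t,x+y,v)-g(t,x,v))$. Since $3/5<2/3$, estimate (b) for the linear operator $\cL$ and interpolation show that
\begin{equation}\label{e:schauder}
g,\ \cL g\in\cC_\infty\quad\Longrightarrow\quad\nabla g,\ \nabla^2g,\ (\delta_yg)_y\in\cC_\infty .
\end{equation}

We argue by induction on $n\ge0$, with $\partial^\gamma=\partial^\gamma_{x,v}$. Assume that $\partial^\gamma f\in\cC_\infty$ for $|\gamma|\le n$, and that $\nabla^i\partial^\gamma f$ and $\nabla^i\delta_y\partial^\gamma f$ belong to $\cC_\infty$ for $|\gamma|<n$ and $0\le i\le2$. Let $g=\partial^\gamma f$ with $|\gamma|=n$. Differentiating the equation gives $\cL g\in\cC_\infty$. So $\nabla^ig,\delta_yg\in\cC_\infty$ by~\eqref{e:schauder}, for all such $\gamma$. Taking differences in the equation for $g$ then gives $\cL\delta_yg\in\cC_\infty$. Hence $\nabla^i\delta_yg$ and $\delta_y\delta_yg$ belong to $\cC_\infty$. The difference quotients of $g$ in $x$ with steps $2^{-p}$ and $2^{-p-1}$ therefore differ by $2^{-p/5}$ times a family in $\cC_\infty$. Summing in $p$ gives $\nabla_xg\in\cC_\infty$, which closes the induction. Time derivatives are obtained from the equation, and bounded time intervals are covered by Definition~\ref{d:reg}. \qed

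\subsection{Proof of Theorem~\ref{t:relax}}

By Theorem~\ref{t:unif} and Proposition~\ref{p:weak}, $f(t)\to\cM$ in the Schwartz class. So $\cM$ has the mass, momentum and energy of $f$, and $H(t):=H(f(t)|\cM)$ satisfies $H'=-\int D\dd x$. Let $T$ be large and set
\[
\mathfrak d:=H(T)-H(T+1),\qquad Z:=[T,T+1]\times\T^3\times B_1 .
\]
For $t\ge T$ we have $1-f\gtrsim1$ everywhere and $f\gtrsim1$ on $B_1$. Thus $\mathsf h:=h(f)$ is bounded in every $C^N(Z)$. We call a quantity \emph{small} if it is $O(\mathfrak d^{1/2-\var})$ for every $\var>0$.

Let $p(t,x)+\lambda(t,x)v$ be the $L^2(B_1)$ projection of $\nabla\mathsf h$ on the maps of this form. By Lemma~\ref{l:geom}(ii), $\|\nabla\mathsf h-p-\lambda v\|_{L^2(Z)}^2\lesssim\mathfrak d$. By~\eqref{e:J}, $\|J\|_{L^1(Z)}^2\lesssim\mathfrak d$. By interpolation, $\nabla\mathsf h-p-\lambda v$ and $\cT\mathsf h=F^{-1}\nabla\cdot J$ are small in every $C^N(Z)$. In particular so is $\partial_{v_i}^3\mathsf h$. We apply
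\[
n\,\partial_{v_i}^{n-1}\partial_{x_i}^{4-n}\mathsf h=\partial_{v_i}^n\partial_{x_i}^{3-n}\cT\mathsf h-\cT\partial_{v_i}^n\partial_{x_i}^{3-n}\mathsf h
\]
for $n=3,2,1$ in turn, and find that $\partial_{x_i}^3\mathsf h$ is small in every $C^N(Z)$. By periodicity, the same is true of $\nabla_x\mathsf h$.

Fix $t\in[T,T+1]$ with $\int D\dd x\le\mathfrak d$. Define $h_1(v)$ by $h_1(0)=\mathsf h(t,0,0)$ and $\nabla h_1=p(t,0)+\lambda(t,0)v$. Its coefficients tend to those of $h(\cM)$ as $T\to\infty$, so $h_1=h(\cM_1)$ for an equilibrium $\cM_1$. The function $y:=\mathsf h(t)-h_1$ is small in $C^1(\T^3\times B_1)$.

Since $a(v-v_*)$ annihilates $\nabla h_1-(\nabla h_1)_*$, we may replace $\xi$ by $\nabla y$ in the first formula of~\eqref{e:D}. We restrict to $v_*\in B_1$ and use Lemma~\ref{l:geom}(i). With $z:=e^{y/2}-1$, this gives
\[
\iint e^{h_1}\jv^{-3}|\nabla z|^2\lesssim\iint F\jv^{-3}|\nabla y|^2\lesssim\mathfrak d+\sup_{\T^3\times B_1}|\nabla y|^2\lesssim\mathfrak d^{1-\var}.
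\]
The weight $e^{h_1}\jv^{-3}$ is comparable to a uniformly log-concave one, so it satisfies a Poincar\'e inequality in $v$. Since $z$ is small on $\T^3\times B_1$, we get $\iint e^{h_1}\jv^{-3}z^2\lesssim\mathfrak d^{1-\var}$. Also $|\sqrt f-\sqrt{\cM_1}|\le e^{h_1/2}|z|$. Interpolating with the bounded moments, we obtain for every $\var>0$
\[
H(f(t)|\cM_1)\lesssim\iint\big(\sqrt f-\sqrt{\cM_1}\big)^2\Big(1+\ln_+\frac f{\cM_1}\Big)
\lesssim\iint\big(\sqrt f-\sqrt{\cM_1}\big)^2\jv^2\lesssim\mathfrak d^{1-\var}.
\]
Because $f$ and $\cM$ have the same conserved quantities, $H(t)=H(f(t)|\cM_1)-H(\cM|\cM_1)$. Therefore
\[
H(T+1)\le C_\var\big(H(T)-H(T+1)\big)^{1-\var}
\]
for all large $T$, which implies $H(T)\lesssim T^{-(1-\var)/\var}$. So $\|f(t)-\cM\|_{L^2}$ decays faster than any power of $t$. Interpolation with Theorem~\ref{t:unif} completes the proof. \qed

\end{document}
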